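\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\makeatletter
\renewcommand{\paragraph}{\@startsection{paragraph}{4}%
  \z@\z@{-\fontdimen2\font}{\normalfont\bfseries}}
\makeatother

\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\TF}{\mathrm{TF}}
\newcommand{\avg}{\operatorname{avg}}

\title[The Ionization Conjecture with Moving Nuclei]{The Ionization Conjecture for Atoms and Molecules with Moving Nuclei}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The ionization conjecture states that \(K\) nuclei of total charge \(Z\) bind at most \(Z+CK\) electrons. For the many-body Schr\"odinger operator it was recently proved under the assumption that the nuclei are clamped~\cite{OpenAI}. We prove it for the full Coulomb Hamiltonian, in which the nuclei are quantum particles of finite mass. The constant depends only on the number of electron spin states and on a lower bound for the nuclear masses. The nuclear charges and statistics are arbitrary, and ground states at the threshold of the continuum are included. We also bound ionization energies and electron affinities independently of the charges. The proof compares the electronic potential with that of a neutral Thomas--Fermi density, through an operator inequality that is uniform in the nuclear geometry.
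\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Negative ions found in nature carry very few extra electrons, however heavy their nuclei are. The ionization problem is to derive this fact from the Schr\"odinger equation. In this paper we do so without treating the nuclei as fixed classical charges.

\paragraph{Ionization conjecture.} The number of electrons bound by \(K\) nuclei of total charge \(Z\) exceeds \(Z\) by at most a constant multiple of \(K\); see~\cite[Problem~9]{Simon2000} and~\cite{Lewin2025}.

Most of the literature concerns clamped nuclei. Ruskai~\cite{Ruskai1982} and Sigal~\cite{Sigal1982} showed that the maximal number \(N_c\) of electrons in an atom is finite, and Lieb~\cite{Lieb1984} obtained
\[
N_c<2Z+K
\]
for all molecules. For fermionic atoms, Lieb, Sigal, Simon, and Thirring~\cite{LSST} proved that \(N_c/Z\to1\) as \(Z\to\infty\). Power-law rates are due to Fefferman and Seco~\cite{FS} and to Seco, Sigal, and Solovej~\cite{SSS}, and explicit improvements of Lieb's bound to Nam~\cite{Nam} and to Hundertmark, Pattakos, and Schulz~\cite{HPS}.

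Bounds on \(N_c-Z\) that do not grow with \(Z\) were first found in approximate theories. Benguria and Lieb~\cite{BL} treated the Thomas--Fermi--von Weizs\"acker model, Solovej~\cite{Solovej2003} treated Hartree--Fock atoms, and Frank, Nam, and Van Den Bosch~\cite{FNV} treated atoms in Thomas--Fermi--Dirac--von Weizs\"acker (TFDW) theory. For two-center TFDW molecules, Chen and Wu~\cite{ChenWu} proved
\[
N_c\le Z+CZ^{153/154}(1+\log Z)^{3/8}
\]
for large \(Z\), with a constant that does not depend on the geometry. Charge-independent bounds for TFDW molecules appear in~\cite{TFDWmol,Wu}.

For the Schr\"odinger operator with clamped nuclei of charges at least one, a preprint of OpenAI~\cite{OpenAI} proves that the ground state energies satisfy
\[
E_N<E_{N-1}\quad\Longrightarrow\quad N\le Z+CK .
\]
It also bounds the ionization energy and the radius of neutral atoms from above and below. It does not cover ground states with \(E_N=E_{N-1}\). This is the result closest to ours.

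Much less is known when the nuclei move. Lieb~\cite{Lieb1984} obtains only a weaker form of his theorem in that case. Ruskai~\cite{Ruskai1990} bounded the number of electrons of a dynamic diatomic molecule, and Solovej~\cite{Solovej1990} proved asymptotic neutrality of diatomic molecules in the Born--Oppenheimer approximation. To our knowledge, no bound on \(N_c-Z\) independent of \(Z\) was available for nuclei of finite mass, even for a single atom.

The first difficulty is that the clamped theorem does not transfer by perturbation. The nuclear kinetic energy acts on the whole electron cloud. For a nucleus of mass \(M\) its effect is expected to be of order \(Z^{7/3}/M\). This is unbounded for the physical relation \(M\sim Z\), whereas binding is decided by energies of order one or smaller.

The second difficulty is that the geometry is itself a quantum variable. One wave function contains configurations in which nuclei nearly coincide and configurations in which they are far apart. Every cutoff adapted to the nuclei costs nuclear kinetic energy, and this cost must not grow with the charges or with \(K\).

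A third difficulty is that the number of electrons in the atomic cores is unbounded. A cutoff that depends on their electrostatic potential would have an unbounded localization error.

Following Chen and Wu~\cite{ChenWu}, who build on~\cite{Solovej2003,FNV}, we compare the electrons with the neutral Thomas--Fermi (TF) density of the whole molecule. They couple this comparison to a localization inequality through the screened potential, and let the geometry enter the cutoffs only through a \(1\)-Lipschitz map. A similar feature suits moving nuclei: we use a local length that is \(1\)-Lipschitz in all nuclear positions simultaneously. Their comparison in the Coulomb norm loses a power of \(Z\), whereas ours is an operator inequality of the form
\begin{equation}\label{eq:idea}
\sum_{i}\frac1{|x-x_i|}\le (H-E)+\int_{\R^3}\frac{\rho^{\TF}(y)}{|x-y|}\,dy+\sum_{j=1}^K\frac{C}{1+|x-R_j|}.
\end{equation}
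Here \(E\) is the lowest energy over all electron numbers, the left side is suitably regularized, and the TF theory has a modified kinetic constant. Taking the expectation in a state of energy \(E\) and letting \(|x|\to\infty\) gives \(N\le Z+CK\).

Inequality~\eqref{eq:idea} is a lower bound for the energy needed to place a unit positive test charge at \(x\). We prove it by a dichotomy. If few electrons are near \(x\), we average the position of the test charge over a small ball and gain from the superharmonicity of the right side. If many electrons are near \(x\), we single out one of them. Its kinetic energy is large by the Pauli principle, and together with the test charge it forms a small dipole, which interacts only weakly with the rest. No cutoff ever depends on the potential of the cores.

Several further ideas come from earlier work. From~\cite{OpenAI} we take the minimization over all electron numbers, the use of local screening estimates in which the excess energy is kept as a parameter, and a local length defined by the nearby nuclear charge. We use none of the results of that paper, nor its conditioning on noisy observations. Test charges go back to Teller's no-binding argument~\cite{Teller,LiebSimon}. Singling out an electron by a partition of unity goes back to~\cite{Ruskai1982,Sigal1982}. Averaging the position of a charge is a standard device for classical Coulomb gases; see~\cite{Thoma}.

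Section~\ref{sec:main} contains the statements and the notation. Section~\ref{sec:upper} bounds the screened potential from above, and Section~\ref{sec:count} deduces a rough bound on the number of electrons in a small ball. The precise form of~\eqref{eq:idea} is proved in Section~\ref{sec:tf}. Section~\ref{sec:exterior} gives an exterior estimate, and Section~\ref{sec:proof} derives the main theorems.

\section{Main Results and Notation}\label{sec:main}

This section defines the model, states the two theorems, and fixes the conventions for their proofs.

\subsection{The molecular Hamiltonian and the main results}

Fix the number \(q\ge1\) of electron spin states and a number \(M_0>0\). Constants \(C,c>0\) depend only on \(q\) and \(M_0\), and any further dependence is shown by a subscript. We consider \(K\ge1\) nuclei with charges \(z_j>0\) and masses \(M_j\in[M_0,\infty)\), measured in electron masses. The choice \(q=2\), \(M_0=1\) covers all physical nuclei. With \(R=(R_1,\dots,R_K)\in\R^{3K}\), put
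\[
Z=\sum_{j=1}^Kz_j,\qquad V(x)=\sum_{j=1}^K\frac{z_j}{|x-R_j|}.
\]

\begin{definition}(Molecular Hamiltonian)
For \(n\ge0\) let
\[
\begin{aligned}
H_n={}&-\sum_{j=1}^K\frac{\Delta_{R_j}}{M_j}+\sum_{j<j'}\frac{z_jz_{j'}}{|R_j-R_{j'}|}\\
&+\sum_{i=1}^n\bigl(-\Delta_{x_i}-V(x_i)\bigr)+\sum_{i<i'}\frac1{|x_i-x_{i'}|}.
\end{aligned}
\]
It acts on square integrable functions of all positions and spins that are antisymmetric in the electrons. Nuclei of equal charge and mass may be bosons or fermions of any spin, or distinguishable. We set \(E_n=\inf\operatorname{spec}H_n\).
\end{definition}

A \emph{ground state} of \(H_n\) is an eigenfunction with eigenvalue \(E_n\) of the operator obtained by removing the center of mass. The eigenvalue need not be isolated.

\begin{theorem}\label{thm:main}(Ionization bound)
There is a constant \(C\), depending only on \(q\) and \(M_0\), with the following property. If \(E_N<E_{N-1}\), or if \(H_N\) has a ground state, then
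\[
N\le Z+CK .
\]
\end{theorem}

The sequence \(E_n\) is nonincreasing, so it is eventually equal to a constant \(E_\infty\).

\begin{theorem}\label{thm:energy}(Ionization energies and outer electrons)
For every \(n\ge0\),
\[
0\le E_n-E_\infty\le CK\bigl(K+(Z-n)_+\bigr)^{7/3},
\]
and \(E_n-E_\infty\ge cK^{-4/3}(Z-n)^{7/3}\) if \(Z-n\ge CK\). In any ground state with \(N\ge Z\) electrons, and for \(0<r\le1\), the expected number of electrons at distance at least \(r\) from all nuclei is at most \(C_Kr^{-3}\).
\end{theorem}

In particular, the ionization energy and the electron affinity of a neutral atom of finite mass are bounded independently of \(Z\). We do not claim that the powers of \(K\) in Theorem~\ref{thm:energy} are optimal.

Besides the existence theorem of TF theory, recalled in Section~\ref{sec:tf}, we use two classical results.

\paragraph{The HVZ theorem.} After removal of the center of mass, the bottom of the essential spectrum is the minimum of \(E(\mathcal A)+E(\mathcal B)\) over all splittings of the particles into two nonempty subsystems~\cite[Section~XIII.5]{RS}. Here \(E(\cdot)\) is the lowest energy of a subsystem with its inherited statistics. Thus the energy is subadditive, \(E_{n+1}\le E_n\le0\), and a system without a ground state has energy \(E(\mathcal A)+E(\mathcal B)\) for some splitting. A single particle counts as having a ground state.

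\paragraph{The Lieb--Thirring inequalities.} For \(W\ge0\), the sum of the negative eigenvalues of \(-\Delta-W\) on \(L^2(\R^3;\mathbb C^q)\) is at least \(-C\int W^{5/2}\). Moreover, matter is stable:
\begin{equation}\label{eq:stability}
E_n\ge-C\Bigl(n+\sum_jz_j^{7/3}\Bigr).
\end{equation}
Both statements are from~\cite{LT}.

\subsection{Notation}

Balls \(B(x,r)\) are open, \(\avg\) denotes a normalized average, and \(\langle y\rangle=(1+|y|^2)^{1/2}\). The dependence of functions on \(R\) is usually suppressed.

\paragraph{Forms and localization.}
Let \(\mu\ge0\) be such that
\[
G_\mu=\inf_{n\ge0}(E_n+\mu n)
\]
is finite. For \(\mu>0\) the infimum is finite and attained. Indeed, \(-\Delta-V\) is a convex combination of hydrogenic operators of charge \(Z\), so that \(E_n\ge-CZ^2n^{1/3}\). We write
\[
\cH=H_n+\mu n-G_\mu\ge0 .
\]
A \emph{wave function} is an \(H^1\) function with the required symmetries, not necessarily normalized. Operator inequalities are meant as inequalities of quadratic forms on wave functions, for every \(n\). An inequality holds \emph{on} a set of configurations if it holds for the wave functions that vanish outside this set.

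For real Lipschitz functions with \(\sum_lf_l^2=1\), the IMS formula reads
\begin{equation}\label{eq:ims}
\begin{gathered}
\langle\Psi,\cH\Psi\rangle=\sum_l\langle f_l\Psi,\cH f_l\Psi\rangle-\Bigl\langle\Psi,\sum_l|\nabla f_l|_*^2\,\Psi\Bigr\rangle,\\
|\nabla f|_*^2=\sum_i|\nabla_{x_i}f|^2+\sum_jM_j^{-1}|\nabla_{R_j}f|^2 .
\end{gathered}
\end{equation}
We call \(\sum_l|\nabla f_l|_*^2\) the localization error. All our cutoffs are symmetric in identical nuclei. Except in Lemma~\ref{lem:removal}, they are also symmetric in the electrons.

\paragraph{Local geometry.}
Let \(\nu\) be the measure with mass \(z_j\) at \(R_j\), and let \(\delta(x)=\min_j|x-R_j|\). For a parameter \(0<\alpha\le1\), define the local length
\[
a(x)=\min\Bigl\{\max\{\delta(x),1\},\ \inf\{r>0:r^3\nu(B(x,r))\ge\alpha\}\Bigr\}.
\]
The value of \(\alpha\) is chosen in the proof of Theorem~\ref{thm:comparison}. All constants before that choice are independent of \(\alpha\). With \(a_*=\min\{1,(\alpha/Z)^{1/3}\}\), the definition gives
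\begin{equation}\label{eq:a}
\begin{gathered}
\max\{\delta(x),a_*\}\le a(x)\le\max\{\delta(x),1\},\\
\nu(B(x,a(x)))\le\alpha a(x)^{-3}.
\end{gathered}
\end{equation}
If \(a(x)<1\), the closure of this ball has charge at least \(\alpha a(x)^{-3}\). Inclusion of balls shows that
\[
|a(x;R)-a(x';R')|\le|x-x'|+\max_j|R_j-R_j'| .
\]
Consequently \(\sum_j|\nabla_{R_j}a(x)|\le1\) almost everywhere, whatever the value of \(K\).

For \(b>0\) put
\[
\cS(x,b)=\{R:b<a(x)<2b\}.
\]
Choose a quadratic partition of unity in the variable \(\log a(x)\), subordinate to the sets \(\cS(x,b)\) with \(b\in2^{\mathbb Z/2}\). Its localization error is at most \(Ca(x)^{-2}\). Thus an inequality that holds on every \(\cS(x,b)\) holds everywhere, up to this error. We refer to this step as \emph{freezing the length}.

\paragraph{Potentials.}
We set
\[
\begin{gathered}
U(x)=\sum_{i=1}^n\frac1{|x-x_i|},\qquad
\widetilde V(x)=\sum_{j=1}^K\frac{z_j}{\max\{|x-R_j|,a(x)/4\}},\\
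w(t)=t^{-4}+t^{-1}.
\end{gathered}
\]
On \(\cS(x,b)\) we write \(V=V_0+V_1\), where \(V_0\) is the potential of the nuclei in \(B(x,b)\). Their total charge is at most \(\alpha b^{-3}\), and \(V_1\) is harmonic in \(B(x,b)\). For \(y\in B(x,b/4)\) we have \(3b/4\le a(y)\le9b/4\), and therefore
\begin{equation}\label{eq:frozen}
V_1(y)\le\widetilde V(y)\le V_1(y)+Cb^{-4},\qquad
w(a(y))\le4w(b)\le64\,w(a(x)).
\end{equation}

\section{An Upper Bound on the Screened Potential}\label{sec:upper}

In this section we prove an operator version of the Sommerfeld bound. The screened potential cannot be large in a ball free of electrons, because new electrons could be inserted there. If such balls are scarce, the electrons that are present lower the potential.

\begin{proposition}\label{prop:upper}
For every integer \(k\ge1\) and every \(x\in\R^3\),
\[
\widetilde V(x)-U(x)-\mu\le k^{-1}\cH+C_kw(a(x)).
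\]
In particular, on \(\cS(x,b)\) and for \(y\in B(x,b/4)\),
\begin{equation}\label{eq:upper}
U(y)\ge V_1(y)-\mu-k^{-1}\cH-C_kw(b).
\end{equation}
\end{proposition}

\begin{proof}
Put \(X(y)=\widetilde V(y)-U(y)-\mu-k^{-1}\cH\). Let \(\lambda\ge0\) be the least number such that \(X(y)\le\lambda w(a(y))\) for all \(y\). It is finite, since \(X(y)\le\widetilde V(y)\le4Z/a(y)\). We work on \(\cS(x,b)\). Let \(r=b/4\), \(\beta=2^{-10}\), \(0<s\le\beta r/2\), and \(y\in B(x,r)\).

Suppose first that \(\Psi\) vanishes whenever an electron lies in \(B(y,s)\). By translating and dilating a fixed family, choose \(k\) smooth normalized orbitals that are radial about \(y\) and have disjoint supports in \(B(y,s)\). Form their antisymmetrized product with \(\Psi\). Because the supports are disjoint, its energy has no exchange terms.

By Newton's theorem, each new electron has repulsion \(U(y)\) with the old electrons. Its attraction to the nuclei is at least \(\widetilde V(y)\), since \(s\le a(y)/4\). The inequality \(\cH\ge0\) for \(n+k\) electrons therefore gives
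\[
\langle\Psi,X(y)\Psi\rangle\le C_k(s^{-2}+s^{-1})\|\Psi\|^2 .
\]

For general \(\Psi\), let \(d(y)=\min_i|x_i-y|\). Apply~\eqref{eq:ims} with two functions of \(d(y)\), one vanishing for \(d(y)\le s\) and the other for \(d(y)\ge2s\). The localization error is at most \(Cs^{-2}\). On the second piece we use the definition of \(\lambda\) and~\eqref{eq:frozen}. This yields
\begin{equation}\label{eq:Xy}
X(y)\le C_k(s^{-2}+s^{-1})+4\lambda w(b)\mathbf 1_{\{d(y)<2s\}} .
\end{equation}

We average over \(y\in B(x,r)\). Let \(m\) be the number of electrons in \(B(x,(1-\beta)r)\). A point of \(B(x,(1-2\beta)r)\) with \(d(y)<2s\) lies within \(2s\) of one of them. Hence
\[
\avg\mathbf 1_{\{d(y)<2s\}}\le6\beta+8ms^3r^{-3}.
\]
Newton's theorem, \eqref{eq:frozen}, and the mean value property of \(V_1\) give
\[
U(x)\ge\avg U+\frac{cm}r,\qquad \widetilde V(x)\le\avg\widetilde V+Cb^{-4}.
\]
Since \(6\cdot64\,\beta<1/2\), it follows from~\eqref{eq:Xy} that
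\[
X(x)\le\frac\lambda2w(a(x))+C_k(s^{-2}+s^{-1})+Cb^{-4}
+m\Bigl(\frac{32\lambda w(b)s^3}{r^3}-\frac cr\Bigr).
\]
Take
\[
s^{-1}=C'\bigl(b^{-1}+(\lambda w(b))^{1/3}b^{-2/3}\bigr),
\]
with \(C'\) so large that \(s\le\beta r/2\) and the coefficient of \(m\) is nonpositive. Each of \(b^{-1},b^{-2},b^{-4}\) is at most \(w(b)\), so
\[
s^{-2}+s^{-1}\le C(1+\lambda^{2/3})w(b).
\]
The error from freezing the length is at most \(Cw(a(x))\). The minimality of \(\lambda\) now implies
\[
\lambda\le\frac\lambda2+C_k(1+\lambda^{2/3}),
\]
and thus \(\lambda\le C_k\). Estimate~\eqref{eq:upper} follows from~\eqref{eq:frozen}.
\end{proof}

\section{A Rough Bound on the Local Number of Electrons}\label{sec:count}

Here we first single out one electron from a crowded ball. We then iterate this operation to bound the number of electrons in the ball by a small multiple of \(\cH\).

\subsection{Singling out one electron}

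We work on \(\cS(x,b)\) and fix \(0<r\le b/40\). For \(s>0\), let \(n_s\) be the number of electrons in \(B(x,s)\). Choose \(0\le\chi\le1\) with \(\chi=1\) on \(B(x,r)\), \(\chi=0\) outside \(B(x,2r)\), and \(|\nabla\chi|\le1/r\). The smoothed count \(m=\sum_i\chi(x_i)^2\) satisfies
\begin{equation}\label{eq:m}
n_r\le m\le n_{2r},\qquad |\nabla m|_*^2\le4mr^{-2}.
\end{equation}
The nearby nuclei are measured by
\[
\tau=\alpha b^{-4}+\sum_jz_j\Bigl(\frac1{\max\{|x-R_j|,r\}}-\frac1b\Bigr)_+ .
\]
Since \(\nu(B(x,b))\le\alpha b^{-3}\), the sum of \(z_j/\max\{|x-R_j|,r\}\) over the nuclei in \(B(x,b)\) is at most \(\tau\). Using Minkowski's inequality for the last estimate, we obtain
\begin{equation}\label{eq:tau}
\alpha b^{-4}\le\tau\le\frac1{rb^3},\qquad
\sum_j|\nabla_{R_j}\tau|\le\frac\tau r,\qquad
\int_{B(x,2r)}V_0^{5/2}\le Cr^3\tau^{5/2}.
\end{equation}

When an electron \(i\) has been singled out, a prime marks a quantity formed from the nuclei and the other \(n-1\) electrons. Thus
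\begin{equation}\label{eq:split}
\cH=\cH'+\mu-\Delta_{x_i}-V(x_i)+U'(x_i).
\end{equation}

\begin{lemma}\label{lem:removal}
There is a constant \(C_0\) such that the following holds. Let \(t\ge\tau\) be a bounded function on \(\cS(x,b)\), and let the wave function \(\Psi\) vanish unless \(R\in\cS(x,b)\) and \(m\ge C_0r^3t^{3/2}\). Put \(\Psi_i=\chi(x_i)m^{-1/2}\Psi\). Then \(\sum_i|\Psi_i|^2=|\Psi|^2\) and
\[
\langle\Psi,\cH\Psi\rangle\ge\sum_i\Bigl\langle\Psi_i,\Bigl(\cH'+\mu+U'(x_i)-V_1(x_i)+t-\frac{n_{2r}}{mr^2}\Bigr)\Psi_i\Bigr\rangle .
\]
\end{lemma}

\begin{proof}
The count \(m\) is bounded away from zero where \(\Psi\ne0\). The derivative of the map \(v\mapsto v/|v|\) has norm at most \(1/|v|\). Applied to \(v=(\chi(x_i))_i\), this shows that the cutoffs \(\chi(x_i)m^{-1/2}\) have localization error at most
\[
\frac1m\sum_i|\nabla\chi(x_i)|^2\le\frac{n_{2r}}{mr^2}.
\]

For fixed \(R\), the function \(m^{-1/2}\Psi\) is antisymmetric in the electrons. Its one-body density matrix \(\gamma\) is therefore bounded by its squared norm, and so is \(\chi\gamma\chi\). Apply the Lieb--Thirring inequality with \(W=(V_0+2t)\mathbf 1_{B(x,2r)}\), use~\eqref{eq:tau}, and integrate over \(R\). For a suitable \(C_0\) we get
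\[
\sum_i\bigl\langle\Psi_i,(-\Delta_{x_i}-V_0(x_i)-2t)\Psi_i\bigr\rangle
\ge-\Bigl\langle\Psi,\frac{C_0r^3t^{5/2}}m\Psi\Bigr\rangle\ge-\langle\Psi,t\Psi\rangle .
\]
The claim follows from~\eqref{eq:ims} and~\eqref{eq:split}.
\end{proof}

For almost every fixed position and spin of electron \(i\), the function \(\Psi_i\) is a wave function of the remaining particles, and it vanishes outside \(\cS(x,b)\). Hence inequalities for \(n-1\) electrons can be applied to primed quantities, with parameters that depend on \(x_i\in B(x,2r)\).

\subsection{A rough bound on \texorpdfstring{\(n_r\)}{the local count}}

\begin{proposition}\label{prop:count}
For \(0<\theta\le1\) and \(0<r\le b/40\), we have on \(\cS(x,b)\)
\[
\frac{n_r}r\le\theta\cH+C_\theta\bigl(r^{-1}+r^{-2}+r^{1/2}b^{-9/2}\bigr).
\]
\end{proposition}

\begin{proof}
Fix an integer \(k\ge32/\theta\), and let \(C_k\) be the constant in~\eqref{eq:upper}. With a large \(D\ge32\) depending on \(k\), put
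\[
\gamma=\frac k{32r},\qquad m_0=D\bigl(1+r^{-1}+(rb^{-3})^{3/2}\bigr).
\]
Since \(n_r\le m\), it suffices to prove
\begin{equation}\label{eq:induction}
\cH\ge\gamma(m-3m_0)\qquad\text{on }\cS(x,b).
\end{equation}
We argue by induction on \(n\), the case \(n=0\) being clear. Localize with two functions of \(m/m_0\) to the sets \(\{m\le2m_0\}\) and \(\{m\ge m_0\}\). By~\eqref{eq:m}, the error is at most \(C/(m_0r^2)\le1/r\) for large \(D\). It remains to prove~\eqref{eq:induction} on each of the two sets with \(1/r\) added to its right side. On the first set this follows from \(\cH\ge0\) and \(\gamma m_0\ge1/r\).

On the second set, Lemma~\ref{lem:removal} applies with \(t=(1+C_k)r^{-1}b^{-3}\), provided \(D\) is large. For \(x_i\in B(x,2r)\), the sphere of radius \(8r\) about \(x_i\) lies in \(B(x,b/4)\). At least \(n_{2r}-1\) other electrons are within \(4r\) of \(x_i\). By Newton's theorem, \(U'(x_i)\) exceeds the mean of \(U'\) over this sphere by at least \((n_{2r}-1)/(8r)\). Averaging~\eqref{eq:upper} over the sphere gives
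\[
\mu+U'(x_i)-V_1(x_i)\ge\frac{n_{2r}-1}{8r}-k^{-1}\cH'-C_kw(b).
\]
We have \(t\ge C_kb^{-4}\) and \(mr\ge D\ge16\). The operator on the right side of Lemma~\ref{lem:removal} is therefore at least
\[
(1-k^{-1})\cH'+\frac m{16r}-\frac{C_k+1}r .
\]
By the induction hypothesis and \(m'\ge m-1\),
\[
(1-k^{-1})\cH'\ge\gamma(m-3m_0)-\frac k{32r}-\frac m{32r}.
\]
Since \(m\ge D\), the sum is at least \(\gamma(m-3m_0)+1/r\) when \(D\) is large. This closes the induction.
\end{proof}

\section{Comparison with the Neutral Thomas--Fermi Potential}\label{sec:tf}

This section establishes the inequality~\eqref{eq:idea}. The reference density depends on \(R\), but it will never be differentiated with respect to \(R\).

\subsection{The reference potential}

Let \(A\ge1\) and \(\alpha=A^{-2}\). For distinct nuclear positions, let \(\rho^{\TF}\) be the neutral minimizer of the TF functional with kinetic term \(\frac35A^{-2/3}\int\rho^{5/3}\). By Lieb and Simon~\cite{LiebSimon}, it exists, is unique, and satisfies
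\[
\begin{gathered}
\rho^{\TF}=A\varphi^{3/2},\qquad\int_{\R^3}\rho^{\TF}=Z,\\
\varphi=V-U^{\TF}\ge0,\qquad U^{\TF}=|\cdot|^{-1}*\rho^{\TF}.
\end{gathered}
\]
The potential \(U^{\TF}\) is continuous, vanishes at infinity, and is bounded in terms of \(A\) and \(Z\). By uniqueness and convexity, these objects depend measurably on \(R\).

\begin{lemma}\label{lem:tf}
There are constants \(C_1,c_1>0\), independent of \(A\), such that for \(R\in\cS(x,b)\),
\begin{equation}\label{eq:tf1}
|U^{\TF}-V_1|\le C_1\alpha b^{-4}\qquad\text{in }B(x,b/4).
\end{equation}
If in addition \(a(x)<1\), then
\begin{equation}\label{eq:tf2}
\varphi\ge c_1(V_0+\alpha b^{-4})\qquad\text{in }B(x,b).
\end{equation}
\end{lemma}

\begin{proof}
Note that \(A\alpha^{3/2}=\alpha\). If \(\widehat V\) is the potential of a positive measure of mass at most \(\alpha b^{-3}\), Jensen's inequality gives
\begin{equation}\label{eq:jensen}
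\sup_yA\int_{B(x,10b)}\frac{\widehat V(v)^{3/2}}{|y-v|}\,dv\le CA(\alpha b^{-3})^{3/2}b^{1/2}=C\alpha b^{-4}.
\end{equation}

The function \(f=V_1-U^{\TF}=\varphi-V_0\) is continuous in \(B(x,b)\), where it satisfies \(\Delta f=4\pi\rho^{\TF}\ge4\pi Af_+^{3/2}\). Put \(b'=3b/4\) and
\[
S(y)=C'\alpha b'^4\bigl(b'^2-|y-x|^2\bigr)^{-4}.
\]
For a large absolute constant \(C'\) we have \(\Delta S\le4\pi AS^{3/2}\) in \(B(x,b')\). The set \(\{f>S\}\) is relatively compact in this ball, and \(f-S\) is subharmonic there. The set is therefore empty, so \(f\le C\alpha b^{-4}\) in \(B=B(x,b/2)\).

By this bound and~\eqref{eq:jensen}, the potential of \(\rho^{\TF}\mathbf 1_B\) is at most \(C\alpha b^{-4}\). Adding this potential to \(f\) gives a function that is harmonic in \(B\) and is at least \(-V_0\) on \(\partial B\). The mean of \(V_0\) over \(\partial B\) is at most \(2\alpha b^{-4}\). Poisson's formula now gives \(f\ge-C\alpha b^{-4}\) in \(B(x,b/4)\), which proves~\eqref{eq:tf1}.

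Suppose that \(a(x)<1\). We can choose a measure \(\widehat\nu\le\nu\) of mass \(\alpha a(x)^{-3}\), supported in the closure of \(B(x,a(x))\), that agrees with \(\nu\) on \(B(x,b)\). Its potential satisfies
\[
\widehat V\ge V_0,\qquad\widehat V\ge\frac{\alpha}{24b^4}\qquad\text{in }B(x,b).
\]
For \(0<\sigma<1\), let \(\widehat\varphi\) be the neutral TF potential of \(\sigma\widehat\nu\). The difference \(\widehat\varphi-\varphi\) tends to \(-\infty\) at the nuclei, vanishes at infinity, and is subharmonic where it is positive. Hence \(\widehat\varphi\le\varphi\), which is Teller's lemma.

The Dirichlet Green function of \(-\Delta/(4\pi)\) in \(B(x,10b)\) is at most \(1/|y-v|\). It is at least \(1/(2|y-v|)\) for \(y\in B(x,b)\) and \(v\in B(x,2b)\). Using \(0\le\widehat\varphi\le\sigma\widehat V\) and~\eqref{eq:jensen}, we find
\[
\widehat\varphi\ge\frac\sigma2\widehat V-C\sigma^{3/2}\alpha b^{-4}\qquad\text{in }B(x,b).
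\]
A small absolute value of \(\sigma\) gives~\eqref{eq:tf2}.
\end{proof}

\subsection{The comparison inequality}

Define
\[
h=|\cdot|^{-1}*\sum_j\langle\cdot-R_j\rangle^{-7/2},\qquad
g=|\cdot|^{-1}*\sum_j\langle\cdot-R_j\rangle^{-5/2}.
\]
The function \(h\) is the potential of a charge of size \(CK\). By Newton's theorem, \(h(x)\) is comparable to \(\sum_j\langle x-R_j\rangle^{-1}\), and \(g(x)\) is comparable to \(\sum_j\langle x-R_j\rangle^{-1/2}\). For \(\varepsilon>0\) put
\[
\widetilde U(x)=\sum_{i=1}^n\frac1{\max\{|x-x_i|,\varepsilon a(x)\}} .
\]

\begin{theorem}\label{thm:comparison}
There are \(A,\Lambda\ge1\) and \(0<\varepsilon<1\), depending only on \(q\) and \(M_0\), such that the following holds. Let \(\eta=\eta(y;R)\) be measurable, with
\[
0\le\eta\le\tfrac12\rho^{\TF},\qquad|\cdot|^{-1}*\eta\le\tfrac12\mu .
\]
Then for every \(x\in\R^3\),
\[
\widetilde U(x)\le\cH+\int_{\R^3}\frac{\rho^{\TF}(y)-\eta(y)}{|x-y|}\,dy+\Lambda h(x).
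\]
\end{theorem}

The choice \(\eta=0\) suffices for Theorem~\ref{thm:main}.

\begin{proof}
The constants are chosen in the order \(A\), \(L\), \(\varepsilon\), \(\Lambda\), where \(L\ge32\) is an auxiliary ratio of lengths. We always require \(\varepsilon\le1/(80L)\).

\emph{Step 1: The quantity to be improved.}
Fix an integer \(\bar n\) and consider only \(n\le\bar n\). For \(\kappa\ge0\) put
\[
p=\Lambda h+\kappa g,\qquad u=|\cdot|^{-1}*(\rho^{\TF}-\eta)+p,\qquad P(y)=\cH+u(y)-\widetilde U(y).
\]
We have \(\widetilde U\le\bar n/(\varepsilon a)\), and by~\eqref{eq:a} this is at most a constant multiple of \(g\). Hence there is a least \(\kappa\ge0\) such that
\begin{equation}\label{eq:P}
P(y)\ge0\qquad\text{for all }y\in\R^3\text{ and }n\le\bar n .
\end{equation}
We must show that \(\kappa=0\).

Fix \(x\) and work on \(\cS(x,b)\). Put \(\ell=\varepsilon b\), and use \(m\) and \(\tau\) from Section~\ref{sec:count} with \(r=4\ell\). Define
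\[
t=(C_1+3)\tau,\qquad m_0=C_2\ell^3\tau^{3/2}+\ell^{-1}+\ell^{-1/2},
\]
where \(C_2=64C_0(C_1+3)^{3/2}\). Then \(m_0\ge C_0r^3t^{3/2}\), and \(C_2\) does not depend on \(A\).

We localize with two functions of \(m/m_0\) to the sets \(\{m\le2m_0\}\) and \(\{m\ge m_0\}\). By~\eqref{eq:m} and~\eqref{eq:tau}, the electronic and nuclear gradients contribute a localization error of at most
\begin{equation}\label{eq:error}
\frac C{m_0\ell^2}+\frac C{\ell^2}\le C\bigl(\ell^{-3/2}+\ell^{-2}\bigr).
\end{equation}

\emph{Step 2: Few electrons.}
Suppose that \(m\le2m_0\), and average over \(y\in B(x,\ell)\). There \(\varepsilon a(y)\le3\ell\). By the mean value property, an electron outside \(B(x,4\ell)\) contributes equally to \(\widetilde U(x)\) and to \(\avg\widetilde U\). Any other electron contributes at most \(1/\ell\) to \(\widetilde U(x)\). Thus
\[
\widetilde U(x)-\avg\widetilde U\le\frac{2m_0}\ell=2C_2\ell^2\tau^{3/2}+2\ell^{-2}+2\ell^{-3/2}.
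\]
The function \(u\) is the potential of a nonnegative density. By Newton's theorem, \(u(x)-\avg u\) is the integral of this density against a nonnegative kernel on \(B(x,\ell)\) of integral \(2\pi\ell^2/5\ge\ell^2\). Since \(\delta(x)<2b\), we obtain
\[
u(x)-\avg u\ge\frac{\ell^2}2\inf_{B(x,\ell)}\rho^{\TF}+c\ell^2\bigl(\Lambda\langle b\rangle^{-7/2}+\kappa\langle b\rangle^{-5/2}\bigr).
\]

If \(b\le1/2\), then \(a(x)<1\), and~\eqref{eq:tf2} gives \(\varphi\ge c_1\tau/2\) in \(B(x,\ell)\). We now fix \(A\), and with it \(\alpha\), so that
\[
\tfrac12A(c_1/2)^{3/2}\ge2C_2+1 .
\]
The TF term then exceeds \(2C_2\ell^2\tau^{3/2}\) by at least \(\ell^2\tau^{3/2}\ge\varepsilon^2\alpha^{3/2}b^{-4}\). If \(b>1/2\), we discard the TF term and note that \(\ell^2\tau^{3/2}\le b^{-4}\le4b^{-2}\) by~\eqref{eq:tau}. In both cases, \(\avg P\ge0\) gives on \(\{m\le2m_0\}\)
\begin{equation}\label{eq:few}
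\begin{aligned}
P(x)\ge{}&c_\varepsilon b^{-4}+c_\varepsilon b^2\bigl(\Lambda\langle b\rangle^{-7/2}+\kappa\langle b\rangle^{-5/2}\bigr)\\
&-C_\varepsilon\bigl(b^{-2}+b^{-3/2}\bigr).
\end{aligned}
\end{equation}

\emph{Step 3: The energy of a small dipole.}
Let \(y\in B(x,8\ell)\) and \(s=L\ell\). We estimate \(U'(y)-\widetilde U'(x)\) for a system of \(n-1\) electrons. Let \(\omega\) be the normalized surface measure on \(\partial B(x,s)\). The harmonic measure of \(B(x,s)\) seen from \(y\) is \((1+F)\,d\omega\), where
\[
1+F(v)=\frac{s(s^2-|y-x|^2)}{|y-v|^3},\qquad|F|\le\frac CL .
\]
We take \(L\) so large that \(|F|\le1\). Since \(U'\) is superharmonic,
\[
U'(y)\ge\int(1+F)U'\,d\omega .
\]
Moreover \(\varepsilon a(x)\ge\ell\), and \(\varepsilon a\le3\ell\) on the sphere. Newton's theorem therefore gives
\[
\widetilde U'(x)\le\int U'\,d\omega+\frac{n_s'}\ell,\qquad
\int(U'-\widetilde U')\,d\omega\le\frac{n_{2s}'}s .
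\]
Writing \(F=F_+-F_-\) and using \(U'\ge\widetilde U'\), we deduce the pointwise bound
\[
U'(y)-\widetilde U'(x)\ge\int\bigl(F_+U'-F_-\widetilde U'\bigr)\,d\omega-\frac{2n_{2s}'}\ell .
\]

For \(v\) on the sphere we have \(p(v)\le Cp(x)\), because \(s\le\max\{\delta(x),1\}/80\). Estimate~\eqref{eq:upper} with \(k=1\), and~\eqref{eq:P} combined with~\eqref{eq:tf1}, give
\[
\begin{aligned}
U'(v)&\ge V_1(v)-\mu-\cH'-Cw(b),\\
\widetilde U'(v)&\le V_1(v)+\cH'+Cw(b)+Cp(x).
\end{aligned}
\]
Finally \(\int FV_1\,d\omega=V_1(y)-V_1(x)\), since \(V_1\) is harmonic. Hence
\begin{equation}\label{eq:dipole}
\begin{aligned}
U'(y)-\widetilde U'(x)\ge{}&V_1(y)-V_1(x)-\frac{2n_{2s}'}\ell\\
&-\frac{C_3}L\bigl(\cH'+\mu+w(b)+p(x)\bigr),
\end{aligned}
\end{equation}
where \(C_3\) is independent of \(L\), \(\varepsilon\), \(\Lambda\), and \(\kappa\). We fix \(L\) so that \(C_3/L\le\alpha/2\).

\emph{Step 4: Many electrons.}
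Let \(\Psi\) vanish unless \(m\ge m_0\), and apply Lemma~\ref{lem:removal}. Where \(\Psi_i\ne0\), the inequality \(m\ge1/\ell\) and~\eqref{eq:tf1} give
\[
\begin{gathered}
\frac{n_{2r}}{mr^2}\le\frac{n_{2s}'+1}\ell,\qquad
\widetilde U(x)\le\widetilde U'(x)+\frac1\ell,\\
u(x)\ge V_1(x)-C_1\tau-\frac\mu2+p(x).
\end{gathered}
\]
We insert these bounds and~\eqref{eq:dipole} with \(y=x_i\). All terms containing \(V_1\) cancel. Since \(C_3/L\le1/2\), the terms containing \(\mu\) have a nonnegative sum. We are left with
\[
\langle\Psi,P(x)\Psi\rangle\ge\sum_i\Bigl\langle\Psi_i,\Bigl(\frac{\cH'+p(x)}2+3\tau-\frac\alpha2w(b)-\frac{3n_{2s}'+2}\ell\Bigr)\Psi_i\Bigr\rangle .
\]
Proposition~\ref{prop:count}, with radius \(2s\le b/40\) and \(\theta=1/(12L)\), gives
\[
\frac{3n_{2s}'}\ell\le\frac12\cH'+C_L\bigl(\ell^{-1}+\ell^{-2}+\varepsilon^{1/2}b^{-4}\bigr).
\]
We fix \(\varepsilon\) so that \(C_L\varepsilon^{1/2}\le\alpha\). Using \(\tau\ge\alpha b^{-4}\) and \(\delta(x)<2b\), we conclude that on \(\{m\ge m_0\}\)
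\begin{equation}\label{eq:many}
P(x)\ge\alpha b^{-4}+c\bigl(\Lambda\langle b\rangle^{-1}+\kappa\langle b\rangle^{-1/2}\bigr)-C\bigl(b^{-1}+b^{-2}\bigr).
\end{equation}

\emph{Step 5: Conclusion.}
The error~\eqref{eq:error} and the error from freezing the length add up to at most \(C(b^{-2}+b^{-3/2})\). Subtract this from~\eqref{eq:few} and from~\eqref{eq:many}. There is a constant \(b_0>0\), independent of \(\Lambda\), such that for \(b\le b_0\) the positive multiple of \(b^{-4}\) dominates all negative terms in each estimate. For \(b\ge b_0\), the terms containing \(\Lambda\) are at least \(c\Lambda b^{-3/2}\) in~\eqref{eq:few} and \(c\Lambda b^{-1}\) in~\eqref{eq:many}. They dominate the negative terms once \(\Lambda\) is a large constant, which we now fix.

Only the terms containing \(\kappa\) remain. Summing over the pieces, we obtain on all wave functions with \(n\le\bar n\)
\[
P(x)\ge c\kappa\,a(x)^2\langle a(x)\rangle^{-5/2}.
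\]
By~\eqref{eq:a}, we have \(a(x)\ge a_*\) and \(g(x)\le CK\langle a(x)\rangle^{-1/2}\). Hence \(P(x)\ge\sigma\kappa g(x)\) for some \(\sigma\in(0,1)\), which may depend on \(K\) and \(Z\) but not on \(x\). Thus~\eqref{eq:P} also holds with \((1-\sigma)\kappa\) in place of \(\kappa\), and minimality forces \(\kappa=0\). Since \(\bar n\) was arbitrary, the theorem follows.
\end{proof}

\section{An Exterior \texorpdfstring{\(L^1\)}{L1}-Estimate}\label{sec:exterior}

We now integrate Proposition~\ref{prop:upper} against a positive measure that surrounds the nuclei and moves with them. The result is needed only for Theorem~\ref{thm:energy}. Let \(N_{\mathrm{ext}}(r)\) be the number of electrons with \(\delta(x_i)\ge r\).

\begin{proposition}\label{prop:exterior}
For \(0<r\le1\),
\[
Z-n+\tfrac12N_{\mathrm{ext}}(2Kr)\le Kr(\cH+\mu)+CKr^{-3}.
\]
\end{proposition}

\begin{proof}
Choose a smooth real function \(\zeta_0\), supported in \([1/2,3/2]\) and symmetric about \(1\), with \(\int\zeta_0^2=1\). Put
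\[
\begin{gathered}
T(y)=\sum_j\frac r{|y-R_j|},\qquad
\xi(y)=\int\min\{T(y),t\}\,\zeta_0(t)^2\,dt,\\
\zeta(y)=(4\pi)^{-1/2}\zeta_0(T(y))\,|\nabla T(y)| .
\end{gathered}
\]
Then \(0\le\xi\le1\), \(\xi=1\) near the nuclei, and \(\xi=T\le1/2\) where \(\delta\ge2Kr\). Since \(T\) is harmonic away from the nuclei, \(-\Delta\xi=4\pi\zeta^2\). Hence \(\xi=|\cdot|^{-1}*\zeta^2\), and \(\int\zeta^2=Kr\) for every \(R\). It follows that
\[
\int\zeta^2(V-U)\,dy=Z-\sum_i\xi(x_i)\ge Z-n+\tfrac12N_{\mathrm{ext}}(2Kr).
\]

On the support of \(\zeta\) we have \(a\ge\delta\ge2r/3\). There~\eqref{eq:a} gives \(V-\widetilde V\le Cr^{-4}\) and \(w(a)\le Cr^{-4}\). Since \(T\le3/2\) on this support, direct differentiation gives \(\sum_j|\nabla_{R_j}\zeta(y)|\le C\delta(y)^{-2}\). Therefore
\[
\int|\nabla\zeta(y)|_*^2\,dy\le C\int_{\{\delta\ge2r/3\}}\delta^{-4}\,dy\le\frac{CK}r .
\]
Apply Proposition~\ref{prop:upper} with \(k=1\), at the point \(y\), to the wave function \(\zeta(y)\Psi\), and integrate over \(y\). The functions \((Kr)^{-1/2}\zeta(y)\) form a continuous quadratic partition of unity in \(R\), so~\eqref{eq:ims} applies. We obtain
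\[
\int\zeta^2(V-U)\,dy\le Kr\bigl(\cH+\mu+Cr^{-4}\bigr)+\frac{CK}r ,
\]
which proves the claim.
\end{proof}

\section{Proof of the Main Theorems}\label{sec:proof}

We first bound the electron numbers that minimize \(E_n+\mu n\). Write \(z_{\max}=\max_jz_j\).

\begin{proposition}\label{prop:mu}
Suppose that \(E_N+\mu N=G_\mu\), and that either \(\mu>0\) or \(H_N\) has a ground state. Then
\[
N\le Z+CK-c\min\{\mu^{3/4},z_{\max}\}.
\]
\end{proposition}

\begin{proof}
Put \(Q=\min\{\mu^{3/4},z_{\max}\}\). We begin by choosing \(\eta\) in Theorem~\ref{thm:comparison}. If \(Q\le1\), take \(\eta=0\). Otherwise let \(r=Q^{-1/3}<1\), and let \(B\) be the ball of radius \(r\) about a nucleus of charge \(z_{\max}\). For \(y\in B\) we have \(a(y)\le r\), so~\eqref{eq:tf2}, applied with center \(y\), gives \(\rho^{\TF}(y)\ge cr^{-6}\). Since \(r^{-4}\le\mu\), a small constant multiple of \(r^{-6}\mathbf 1_B\) is an admissible \(\eta\), and its mass is \(cQ\).

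In both cases the theorem reads \(\widetilde U(x)\le\cH+u(x)\), where \(u\) is the potential of a nonnegative density of mass at most
\[
Z_*=Z+CK-cQ .
\]

Assume first that \(H_N\) has a normalized ground state. Multiply it by a smooth normalized function of the center of mass, dilated so that its support lies in \(B(0,\lambda)\). The resulting wave function \(\Psi_\lambda\) satisfies \(\langle\Psi_\lambda,\cH\Psi_\lambda\rangle=O(\lambda^{-2})\). With probability tending to one as \(\lambda\to\infty\), all particles lie in \(B(0,2\lambda)\).

Put \(s=\lambda^{3/2}\). On that event, \(\widetilde U(x)\ge N/(s+2\lambda)\) for \(|x|=s\). By Newton's theorem, the mean of \(u\) over the sphere \(|x|=s\) is at most \(Z_*/s\) for every \(R\). Taking expectations and averaging over this sphere, we find
\[
(1-o(1))\frac N{s+2\lambda}\le O(\lambda^{-2})+\frac{Z_*}s .
\]
Multiplying by \(s\) and letting \(\lambda\to\infty\) gives \(N\le Z_*\).

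It remains to treat \(\mu>0\) when there is no ground state. We use induction on \(K\). By the HVZ theorem, \(E_N=E(\mathcal A)+E(\mathcal B)\) for some splitting into nonempty subsystems. The electron number of each subsystem minimizes its energy plus \(\mu\) times that number. Otherwise subadditivity would contradict \(E_N+\mu N=G_\mu\).

A system consisting of electrons alone has energy zero. As \(\mu>0\), both subsystems must therefore contain nuclei. In particular this case does not occur for \(K=1\). For \(K\ge2\) the induction hypothesis applies to both subsystems, and one of them contains a nucleus of charge \(z_{\max}\). Adding the two bounds proves the claim with the same constants.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that \(E_N<E_{N-1}\), and take \(0<\mu<(E_{N-1}-E_N)/N\). Then \(E_n+\mu n>E_N+\mu N\) for all \(n<N\). Every minimizer of \(E_n+\mu n\) is thus at least \(N\), and Proposition~\ref{prop:mu} gives \(N\le Z+CK\).

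It follows that \(E_n=E_\infty\) for all \(n\ge N_*:=\lfloor Z+CK\rfloor\), and that \(G_0=E_\infty\) is finite. If \(H_N\) had a ground state for some \(N>N_*\), Proposition~\ref{prop:mu} would apply with \(\mu=0\) and give \(N\le N_*\), a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
For \(\mu\ge1\), let \(N_\mu\) minimize \(E_n+\mu n\). With \(N_\mu\) electrons the infimum of \(\cH\) is zero. Proposition~\ref{prop:exterior} with \(r=\mu^{-1/4}\) therefore gives
\begin{equation}\label{eq:Nmu}
N_\mu\ge Z-C_4K\mu^{3/4}.
\end{equation}

Let \(d=K+(Z-n)_+\) and \(\mu=(C'd)^{4/3}\), with a large constant \(C'\). If \(z_{\max}\ge C'd\), then Proposition~\ref{prop:mu} gives \(N_\mu\le Z-(Z-n)_+\le n\). By the minimality of \(N_\mu\) and~\eqref{eq:Nmu},
\[
E_n\le E_{N_\mu}\le E_\infty+\mu(N_*-N_\mu)\le E_\infty+CKd^{7/3}.
\]
If \(z_{\max}<C'd\), then \(N_*\le CKd\). The same bound then follows from \(E_n\le0\) and from~\eqref{eq:stability} applied to \(E_\infty=E_{N_*}\).

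For the lower bound, minimality and~\eqref{eq:Nmu} give, for every \(\mu\ge1\),
\[
E_n-E_\infty\ge\mu(N_\mu-n)\ge\mu\bigl(Z-n-C_4K\mu^{3/4}\bigr).
\]
If \(Z-n\ge2C_4K\), the choice \(\mu^{3/4}=(Z-n)/(2C_4K)\) yields the stated estimate.

Finally, consider a ground state with \(N\ge Z\). Take the expectation of Proposition~\ref{prop:exterior}, with \(\mu=0\) and with \(r/(2K)\) in place of \(r\), in the states \(\Psi_\lambda\) constructed as in the proof of Proposition~\ref{prop:mu}. The count \(N_{\mathrm{ext}}\) does not depend on the center of mass. Letting \(\lambda\to\infty\), we see that the expectation of \(N_{\mathrm{ext}}(r)\) is at most
\[
2(N-Z)+r(E_N-E_\infty)+CK^4r^{-3}\le C_Kr^{-3}.\qedhere
\]
\end{proof}

\end{document}
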